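\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\usepackage[a4paper,left=2cm,right=2cm,top=3cm,bottom=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\vth}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\ba}{\boldsymbol{a}}
\newcommand{\bff}{\boldsymbol{f}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dert}{\partial_t}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\intom}{\int_\Omega}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dy}{\,\mathrm{d}y}
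\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\ds}{\,\mathrm{d}s}

\begin{document}

\title[Global regularity for a shear-thinning Navier--Stokes--Fourier system]{On the global regularity of planar flows of shear-thinning heat-conducting fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spatially periodic planar flows of an incompressible heat-conducting fluid whose stress depends on the temperature and has power-law growth with exponent $p$. Both convection and viscous heating are retained. For every $1<p<2$ and for finite-energy data of any size, we construct a global solution that is smooth at all positive times. Smooth data give a unique global smooth solution, and unforced flows converge exponentially to equilibrium with all derivatives. The temperature dependence of the stress need not be small, monotone or convex. In particular, the Carreau--Arrhenius model is covered for every activation energy.

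The core of the proof is a bound for the enstrophy and for the Fisher information of the temperature in terms of the total energy. It rests on the logarithmic divergence of the planar heat potential and on the slow diffusion of momentum at high shear rates.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity of solutions to the system
\begin{align}
\dert\bu+\diver(\bu\otimes\bu)-\diver\cS+\nabla\pi&=\bff,\label{i1}\\
\diver\bu&=0,\label{i2}\\
\dert\vth+\diver(\vth\bu)-\diver(\kappa(\vth)\nabla\vth)&=\cS:D\bu\label{i3}
\end{align}
in $(0,\infty)\times\Omega$, where $\Omega:=\rr^2/\mathbb{Z}^2$, with the initial conditions
\begin{equation}\label{ic}
\bu(0)=\bu_0,\qquad \vth(0)=\vth_0 .
\end{equation}
The unknowns are the velocity $\bu$, the pressure $\pi$ and the temperature $\vth$. We write $D\bu$ for the symmetric part of $\nabla\bu$, $\cS=\cS^*(\vth,D\bu)$ for the viscous stress, $\kappa$ for the heat conductivity and $\bff$ for the body force. For a smooth solution, \eqref{i3} is equivalent to the balance of the entropy $\eta=\ln\vth$,
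\begin{equation}\label{i4}
\dert\eta+\diver(\eta\bu)-\diver(\kappa(\vth)\nabla\eta)=\frac{\cS:D\bu}{\vth}+\kappa(\vth)|\nabla\eta|^2 .
\end{equation}

The energy estimate places the heat source in \eqref{i3} only in $L^1$. It therefore gives no modulus of continuity for the viscosity, whereas such a modulus is what one needs in order to improve the integrability of the source substantially. We show how to break this circle for shear-thinning fluids.

\subsection{Constitutive relations}
Fix $p\in(1,2)$ and $\vth_*>0$, and put $\langle\cD\rangle:=(1+|\cD|^2)^{1/2}$. The mapping $\cS^*:[\vth_*,\infty)\times\rr^{2\times2}_{sym}\to\rr^{2\times2}_{sym}$ is smooth and $\cS^*(\vth,0)=0$. There are $\underline\nu,\overline\nu>0$ such that, for all $\vth\ge\vth_*$ and all symmetric $\cD,\cB$,
\begin{gather}
\partial_\cD\cS^*(\vth,\cD)\cB:\cB\ge\underline\nu\langle\cD\rangle^{p-2}|\cB|^2,\qquad
|\partial_\cD\cS^*(\vth,\cD)\cB|\le\overline\nu\langle\cD\rangle^{p-2}|\cB|,\label{S1}\\
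\vth\,|\partial_\vth\cS^*(\vth,\cD)|\le\overline\nu\langle\cD\rangle^{p-1}.\label{S2}
\end{gather}
The conductivity is smooth on $[\vth_*,\infty)$ and satisfies
\begin{equation}\label{kap}
0<\underline\kappa\le\kappa\le\overline\kappa,\qquad \limsup_{\vth\to\infty}\kappa(\vth)<2\liminf_{\vth\to\infty}\kappa(\vth).
\end{equation}
The second condition follows from the first if $\kappa$ has a limit at infinity, for example if it is monotone. No relation among $\underline\nu,\overline\nu,\underline\kappa,\overline\kappa$ is required.

The main example is the Carreau law
\[
\cS^*(\vth,\cD)=\nu(\vth)\big(1+\gamma(\vth)|\cD|^2\big)^{\frac{p-2}{2}}\cD,
\]
where $\nu,\gamma$ lie between positive constants and $\vth\nu'$, $\vth\gamma'$ are bounded. This allows $\nu=\nu_0a$, $\gamma=\gamma_0a^2$ with the Arrhenius factor $a=\exp(b/\vth)$ or the Vogel--Fulcher factor $a=\exp(b/(\vth-\vth_V))$, $\vth_V<\vth_*$, for every $b$.

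\subsection{Notation}
The norms of $L^q(\Omega)$ and $W^{1,q}(\Omega)$ are $\|\cdot\|_q$ and $\|\cdot\|_{1,q}$. The scalar product in $L^2(\Omega)$ is $(\cdot,\cdot)$, and $\PP$ is the Leray projection. Functions on $\Omega$ are identified with periodic functions on $\rr^2$, and $\dot z:=\dert z+\bu\cdot\nabla z$. We use Korn's inequality, the boundedness of the Riesz transforms on $L^q(\Omega)$ for $1<q<\infty$, and the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\|z\|_r^r\le C\|z\|_q^q\|z\|_{1,2}^{r-q},\qquad 1\le q\le r<\infty .
\end{equation}

\subsection{Assumptions on data}
We assume that
\begin{equation}\label{data}
\bff\in C^\infty([0,\infty)\times\Omega),\quad \bu_0\in L^2(\Omega),\quad \diver\bu_0=0,\quad \vth_0\in L^1(\Omega),\quad \operatorname*{ess\,inf}_\Omega\vth_0>\vth_* .
\end{equation}
After passing to a translating frame and modifying the pressure, we may and do assume that $\bu$ and $\bff$ have zero mean value and that $\diver\bff=0$. A \emph{smooth solution on $[0,T]$} is a solution of \eqref{i1}--\eqref{i3} of class $C^\infty([0,T]\times\Omega)$ with $\vth\ge\vth_*$.

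\subsection{Main results}

\begin{thm}[On global regularity]\label{thmA}
Let $1<p<2$ and let \eqref{S1}--\eqref{kap} and \eqref{data} hold. Then there is $(\bu,\pi,\vth)\in C^\infty((0,\infty)\times\Omega)$ which satisfies \eqref{i1}--\eqref{i3} and \eqref{i4} pointwise, such that
\[
\bu\in C([0,\infty);L^2(\Omega))\cap L^p_{loc}([0,\infty);W^{1,p}(\Omega)),\qquad \vth\in C([0,\infty);L^1(\Omega)),\qquad \vth\ge\operatorname*{ess\,inf}_\Omega\vth_0,
\]
and \eqref{ic} holds. It has the following further properties.
\begin{itemize}
\item[{\bf A)}] If $\bu_0$ and $\vth_0$ are smooth, then the solution is smooth on $[0,\infty)\times\Omega$, and $(\bu,\vth)$ is unique among smooth solutions.
\item[{\bf B)}] If $\bff=0$ and $\vth_\infty:=\intom(\frac12|\bu_0|^2+\vth_0)\dx$, then there is $c>0$ such that
\[
\|\bu(t)\|_{C^k(\Omega)}+\|\vth(t)-\vth_\infty\|_{C^k(\Omega)}\le C_ke^{-ct}\qquad\text{for all }t\ge1,\ k\in\mathbb N.
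\]
\end{itemize}
\end{thm}

The decisive step is the following estimate, in which the initial state enters only through its energy.

\begin{thm}[On the enstrophy and the Fisher information]\label{thmB}
Let $p$, $\cS^*$, $\kappa$ and $\bff$ be as above, and let $0<\tau<T\le1$ and $E>0$. Every smooth solution on $[0,T]$ with $\intom(\frac12|\bu(0)|^2+\vth(0))\dx\le E$ satisfies
\[
\sup_{t\in[\tau,T]}\intom\Big(|\nabla\bu|^2+\frac{|\nabla\vth|^2}{\vth}\Big)\dx+\int_\tau^T\!\!\intom\Big(\langle D\bu\rangle^{p-2}|\nabla D\bu|^2+\frac{|\nabla\vth|^4}{\vth^3}\Big)\dx\dt\le C,
\]
where $C$ depends only on $\tau$, $E$, $\bff$, $\cS^*$ and $\kappa$.
\end{thm}

Let us describe the mechanism. The growth of the first integral is governed by $\intom\langle D\bu\rangle^{2p}/\vth\dx$. This term can be absorbed unless the entropy production $\cS:D\bu/\vth$ has mass of order one in some small disc, say of radius $r$. In the plane, such a mass cannot survive for a time $Rr^2$ with $R$ large, because it would produce a temperature about $\ln R$ times the actual one. The shear rate must therefore have changed on the time scale $r^2$ of heat conduction. For $p<2$, however, the effective viscosity is small where the shear rate is large, so such a fast change costs a large amount of dissipation. Lemma~\ref{key} turns this into an inequality.

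The argument needs $p<2$, and it uses periodicity to remove the convective term from the enstrophy balance. We make no claim about $p\ge2$, about no-slip walls, or about uniqueness for data that merely have finite energy.

\subsection{State of the art}
Large-data weak solutions for incompressible heat-conducting fluids were constructed by Consiglieri \cite{Con} and in \cite{BFM,BMR}. Planar shear-thinning fluids were treated by Bul\'{\i}\v{c}ek and Ulrych \cite{BU}. Recent work asks which properties of classical solutions these weak solutions retain. Our starting point is the paper of Bul\'{\i}\v{c}ek, Kaplick\'y and Wintrov\'a \cite{BKW}. For $p\ge2$ in bounded planar domains, they obtain a weak solution that satisfies \eqref{i4} and has $\vth\in C([0,T];L^1)$. Abbatiello, Bul\'{\i}\v{c}ek and Kaplick\'y \cite{ABK} prove stability of the steady state for three-dimensional generalized solutions, including shear-thinning ones, with \eqref{i4} weakened to an inequality.

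Regularity is much less understood. Bul\'{\i}\v{c}ek, Kaplick\'y and M\'alek \cite{BKM} proved $L^2$-maximal regularity for a class of temperature-dependent viscosities when convection is omitted. The closest result to ours is due to Bul\'{\i}\v{c}ek, M\'alek and Shilkin \cite{BMS}. They obtained classical planar periodic solutions under additional structural assumptions on the stress. Mucha and \'Swierczewska-Gwiazda \cite{MS} found regular solutions when the viscosity grows with the temperature and the initial temperature is large. For isothermal periodic flows, the enstrophy estimate for all $p>1$ is classical \cite{MNRR}, and Kaplick\'y, M\'alek and Star\'a \cite{KMS} proved H\"older continuity of $\nabla\bu$ for $p>4/3$. Theorem~\ref{thmA} covers the whole shear-thinning range for the coupled system. The entropy equality and the continuity in time then hold along with full smoothness.

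Several tools are borrowed. The Fisher information of the temperature was used in thermoelasticity by Bies and Cie\'slak \cite{BC}; see \cite{CFH} for nonlinear versions. Its dissipation is computed as in Otto \cite{Ot}, under a form of McCann's condition \cite{Mc}. We use the heat kernel bounds of Qian and Xi \cite{QX}, and the pointwise use of maximal functions is in the spirit of Hedberg \cite{He}. In Section~\ref{sec3} we follow the plan of Ne\v{c}as and \v{S}ver\'ak \cite{NS} and of \cite{KMS}: first improve $\dert\bu$, then argue at fixed time. The improvement comes here from a reverse H\"older inequality in time alone; related estimates of time derivatives are in \cite{FS}. The attainment of the initial temperature is shown as in \cite{BKW}.

\section{Proof of the enstrophy bound - Theorem~\ref{thmB}}\label{sec2}

In this section $(\bu,\vth)$ is as in Theorem~\ref{thmB}. Positive constants $c,C$ may depend on $E$, $\bff$, $\cS^*$ and $\kappa$, but not on $T$ or otherwise on the solution.

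\subsection{Energy estimates}
We abbreviate
\[
m:=\langle D\bu\rangle,\qquad V:=m^{p/2},\qquad d:=m^{\frac{p-2}{2}}|\nabla D\bu|,\qquad g:=\cS:D\bu,
\]
and introduce the functions of time
\[
M:=\intom m^p\dx,\qquad Y:=\intom m^2\dx,\qquad G:=\intom d^2\dx,\qquad \Phi:=\intom\frac{m^{2p}}{\vth}\dx .
\]
Then $1\le M\le Y$ and $|\nabla V|\le d$. By \eqref{S1},
\begin{equation}\label{gbound}
|\cS|\le Cm^{p-1},\qquad \underline\nu\, m^{p-2}|D\bu|^2\le g\le Cm^p .
\end{equation}
Applying \eqref{GN} to $V$ gives
\begin{equation}\label{GNV}
\|V\|_4^4\le CM(M+G),\qquad Y\le CM(M+G)^{\frac{2-p}{p}} .
\end{equation}
The identities $\frac12\ddt\|\bu\|_2^2+\intom g\dx=(\bff,\bu)$ and $\ddt\intom\vth\dx=\intom g\dx$ yield
\begin{equation}\label{energy}
\sup_{[0,T]}\big(\|\bu\|_2+\|\vth\|_1\big)+\int_0^TM\dt\le C .
\end{equation}
Testing \eqref{i3} by $\vth^{-1/2}$ bounds $\nabla\vth^{1/4}$ in $L^2((0,T)\times\Omega)$. Hence \eqref{GN} with $z=\vth^{1/4}$, $r=6$, $q=4$ gives
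\begin{equation}\label{th32}
\int_0^T\!\!\intom\vth^{3/2}\dx\dt\le C .
\end{equation}

\subsection{Enstrophy and Fisher information}
Let $\cQ(s):=1+\int_{\vth_*}^s\kappa$. By \eqref{kap}, $\liminf_{s\to\infty}s\kappa(s)/\cQ(s)>1/2$. So there are $\delta_0\in(0,1/2)$ and a large $L\ge1$ with
\begin{equation}\label{McC}
(s+L)\kappa(s)\ge\big(\tfrac12+\delta_0\big)\cQ(s)\qquad\text{for all }s\ge\vth_* .
\end{equation}
Put
\[
\varrho:=\vth+L,\qquad w:=\cQ(\vth),\qquad h=h(\vth):=\int_{\vth_*}^\vth\frac{\kappa(s)}{s+L}\ds .
\]
The functions $\vth,\varrho,w$ are mutually comparable, $\nabla w=\varrho\nabla h$, and $|\nabla h|$ is comparable to $|\nabla\vth|/\vth$. Equation \eqref{i3} reads $\dot\vth=\Delta w+g$. We define
\[
I:=\intom\varrho|\nabla h|^2\dx,\qquad H:=\intom\varrho\big(|\nabla^2h|^2+|\nabla h|^4\big)\dx,\qquad A:=\intom m^p|\nabla h|^2\dx,
\]
and set $Z:=Y+I$ and $W:=G+H+A$.

\begin{lemma}\label{lemZ}
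We have $\ddt Z+cW\le C\Phi+C(1+I)Y$.
\end{lemma}

\begin{proof}
By \eqref{S1}, \eqref{S2} and Young's inequality,
\begin{equation}\label{ell}
(\diver\cS,\Delta\bu)=\sum_k(\partial_k\cS,\partial_kD\bu)\ge cG-CA .
\end{equation}
For planar periodic solenoidal fields, $(\bu\cdot\nabla\bu,\Delta\bu)=0$ and $\|\nabla\bu\|_2^2=2\|D\bu\|_2^2$. Testing \eqref{i1} by $-\Delta\bu$ therefore gives
\begin{equation}\label{dY}
\ddt Y+cG\le CA+CY .
\end{equation}

The variational derivative of $I$ with respect to $\vth$ is
\[
|\nabla h|^2-2h'(\vth)\diver(\varrho\nabla h)=-|\nabla h|^2-2\kappa\Delta h .
\]
We use $\kappa\Delta w=\varrho\kappa\Delta h+\nabla w\cdot\nabla h$ and $\Delta|\nabla h|^2=2|\nabla^2h|^2+2\nabla h\cdot\nabla\Delta h$, and integrate by parts. This leads to
\begin{equation}\label{dI}
\ddt I+2\intom\Big(w|\nabla^2h|^2+(\varrho\kappa-w)(\Delta h)^2\Big)\dx
=-\intom g\big(|\nabla h|^2+2\kappa\Delta h\big)\dx-2\intom\varrho\,D\bu:(\nabla h\otimes\nabla h)\dx .
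\end{equation}
Since $(\Delta h)^2\le2|\nabla^2h|^2$, condition \eqref{McC} shows that the integrand on the left is at least $2\delta_0w|\nabla^2h|^2$. Moreover,
\[
\intom\varrho|\nabla h|^4\dx=-\intom w\diver(|\nabla h|^2\nabla h)\dx\le C\intom\varrho|\nabla h|^2|\nabla^2h|\dx,
\]
so the integral on the left of \eqref{dI} is at least $cH$.

The first term on the right of \eqref{dI} is at most $C\Phi^{1/2}H^{1/2}$. By the embedding $W^{1,1}\hookrightarrow L^2$, the second is at most
\[
CY^{1/2}\big\|\varrho|\nabla h|^2\big\|_{1,1}\le CY^{1/2}\big(I+I^{1/2}H^{1/2}\big).
\]
Finally, $A\le\Phi^{1/2}H^{1/2}$. We add \eqref{dY} and \eqref{dI} and apply Young's inequality.
\end{proof}

\subsection{The heat potential}
We use the following result of Qian and Xi \cite[Theorem 2.1]{QX}. Let $\mathcal A(t,x)$ be a matrix field on $[0,\infty)\times\rr^2$ that is smooth and bounded with all derivatives. Suppose that its symmetric part is uniformly elliptic. Then the fundamental solution of $\dert-\diver(\mathcal A\nabla)$ satisfies
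\begin{equation}\label{Aronson}
\frac{1}{C(t-s)}e^{-\frac{C|x-y|^2}{t-s}}\le\Gamma(t,x;s,y)\le\frac{C}{t-s}e^{-\frac{|x-y|^2}{C(t-s)}} .
\end{equation}
Here $C$ depends only on the upper and lower bounds of the symmetric part and on the norm of the skew part in $L^\infty(0,\infty;BMO(\rr^2))$.

Since $\bu$ has zero mean, it has a periodic stream function $\psi$. By Poincar\'e's inequality and \eqref{energy}, $\|\psi(t)\|_{BMO(\rr^2)}\le C\|\bu(t)\|_2\le C$. The operator $\dert+\bu\cdot\nabla-\diver(\kappa(\vth)\nabla)$ has the above form, with symmetric part $\kappa(\vth)\mathrm{Id}$ and skew entries $\pm\psi$ (extended smoothly beyond $T$). Duhamel's formula, $g\ge0$ and \eqref{Aronson} now give, for $0\le t_1<t\le T$,
\begin{align}
\vth(t,x)&\ge c\int_0^t\frac1{t-s}\int_{B_{\sqrt{t-s}}(x)}g(s,y)\dy\ds,\label{lower}\\
\|\vth(t)\|_\infty&\le\frac{C}{t-t_1}+C\int_{t_1}^t(t-s)^{-p/2}\|g(s)\|_{2/p}\ds .\label{upper}
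\end{align}

\subsection{Absorption of the critical term}
Fix $N:=1/(p-1)>1$.

\begin{lemma}\label{key}
For every $\eps>0$ there is $C_\eps$ such that
\[
\int_0^Tt^N\Phi\dt\le\eps\int_0^Tt^NW\dt+C_\eps\int_0^TM\,(1+t^NY)\dt .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Transport of the shear rate.} We write \eqref{i1} as
\[
\dot\bu=\ba-\nabla\pi_c,\qquad \ba:=\PP\diver\cS+\bff,\qquad -\Delta\pi_c=\operatorname{tr}\big((\nabla\bu)^2\big).
\]
Since $p<2$, we have $|\nabla\cS|\le C(d+V|\nabla h|)$. Together with the Calder\'on--Zygmund and Korn inequalities, this gives
\begin{equation}\label{api}
\|\ba\|_2^2\le C(1+W),\qquad \|\nabla^2\pi_c\|_{\frac{p+1}{2}}\le C\|m\|_{p+1}^2 .
\end{equation}
The material derivative of $\nabla\bu$ is $\nabla\dot\bu-(\nabla\bu)^2$. The square of a trace-free $2\times2$ matrix is a multiple of the identity, so $D\bu:(\nabla\bu)^2=0$. Consequently,
\begin{equation}\label{mdot}
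\dot m=\frac{D\bu}{m}:\big(\nabla\ba-\nabla^2\pi_c\big).
\end{equation}

\emph{Step 2: The local scale.} Let $\delta\in(0,1)$ and $K\ge8$. A number $R=R(\delta)>1$ will be fixed in Step 3. Constants without a subscript do not depend on $\delta$, $R$ or $K$. Fix a point $(t,x)\in(0,T]\times\Omega$ and define the numbers
\[
\lambda:=m(t,x),\qquad r:=\delta\Big(\frac{\vth(t,x)}{\lambda^p}\Big)^{1/2},\qquad \beta:=\frac{\lambda^p}{r^2}.
\]
The integrand of $\Phi$ at $(t,x)$ equals $\delta^2\beta$. If $\lambda\le K$ or $Rr^2\ge t/2$, then
\begin{equation}\label{case1}
\delta^2\beta\le C_{\delta,K}\,\lambda^p/t .
\end{equation}
From now on let $\lambda>K$ and $Rr^2<t/2$.

Fix a smooth $\chi:\rr\to[0,1]$ with $\chi=0$ on $(-\infty,1/4]$ and $\chi=1$ on $[1/2,\infty)$. Let $\varphi\ge0$ be a mollifier supported in $B_r(x)$, with integral one and $\varphi+r|\nabla\varphi|\le Cr^{-2}$. We follow the quantity
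\[
\sigma(s):=\int_{B_r(x)}\varphi(y)\,\chi\big(m(s,y)/\lambda\big)\dy .
\]
If $\sigma(t)\le1/2$, then $m(t,\cdot)<\lambda/2$ on a subset of $B_r(x)$ of measure at least $cr^2$. Therefore
\[
c\lambda^{p/2}\le\fint_{B_r(x)}|V(t,x)-V(t,y)|\dy\le Cr\,(\cM d)(t,x),
\]
where $\cM$ is the Hardy--Littlewood maximal operator in space. In this case
\begin{equation}\label{case2}
\delta^2\beta\le C\delta^2(\cM d)^2(t,x).
\end{equation}

\emph{Step 3: A concentration cannot persist.} Suppose that $\sigma(s)>1/4$ for all $s\in[t-Rr^2,t-r^2]$. For each such $s$ we then have $m(s,\cdot)>\lambda/4\ge2$ on a subset of $B_r(x)$ of measure at least $cr^2$. On that subset $g\ge c\lambda^p$ by \eqref{gbound}. Thus \eqref{lower} gives
\[
\vth(t,x)\ge c_0\lambda^pr^2\ln R=c_0\delta^2\,\vth(t,x)\ln R,
\]
with $c_0$ independent of $\delta,R,K$. We choose $R:=\exp(2/(c_0\delta^2))$, which makes this impossible. Hence, in the remaining case $\sigma(t)>1/2$,
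\begin{equation}\label{change}
\int_{t-Rr^2}^t|\sigma'(s)|\ds\ge\frac14 .
\end{equation}

\emph{Step 4: The cost of a fast change.} Let $\cB:=\chi'(m/\lambda)D\bu/(\lambda m)$. This field vanishes unless $\lambda/4\le m\le\lambda/2$, so
\[
|\cB|\le C\lambda^{-1},\qquad|\nabla\cB|\le C\lambda^{-1-p/2}d .
\]
Also $\chi(m/\lambda)\le C\lambda^{-p/2}V$. By \eqref{mdot} and integration by parts,
\[
\sigma'=\int_{B_r(x)}\Big(\chi(m/\lambda)\,\bu\cdot\nabla\varphi-\ba\cdot\diver(\varphi\cB)-\varphi\,\cB:\nabla^2\pi_c\Big)\dy .
\]
With $Q_r:=(t-Rr^2,t)\times B_r(x)$, inequality \eqref{change} becomes
\[
1\le CRr^2\fint_{Q_r}\Big(\frac{|\bu|V}{\lambda^{p/2}r}+\frac{|\ba|}{\lambda r}+\frac{d\,|\ba|}{\lambda^{1+p/2}}+\frac{|\nabla^2\pi_c|}{\lambda}\Big).
\]
Multiplying by $\beta$, we obtain
\[
\beta\le CR\fint_{Q_r}\Big(\beta^{1/2}|\bu|V+\beta^{1/2}\lambda^{\frac{p-2}{2}}|\ba|+\lambda^{\frac{p-2}{2}}d\,|\ba|+\lambda^{p-1}|\nabla^2\pi_c|\Big).
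\]
Young's inequality and $\lambda^{p-2}\le\lambda^{(p-2)/2}$ then give
\begin{equation}\label{case3}
\beta\le C_\delta\Big(\fint_{Q_r}|\bu|V\Big)^2+C_\delta\lambda^{\frac{p-2}{2}}\fint_{Q_r}\big(d^2+|\ba|^2\big)+C_\delta\lambda^{p-1}\fint_{Q_r}|\nabla^2\pi_c| .
\end{equation}
The middle term carries a negative power of $\lambda$. Since $\lambda>K$ and $r^2\ge\delta^2\vth_*\lambda^{-p}$,
\begin{equation}\label{gain}
\lambda^{\frac{p-2}{2}}\le C_\delta K^{\frac{p-2}{4}}r^\gamma,\qquad\gamma:=\frac{2-p}{2p}>0 .
\end{equation}

\emph{Step 5: Integration.} For $\alpha\in\{0,\gamma\}$ define
\[
\cM_\alpha z(t,x):=\sup_{0<Rr^2<t/2}r^\alpha\fint_{Q_r}|z| .
\]
By \eqref{case1}, \eqref{case2}, \eqref{case3} and \eqref{gain}, at every point of $(0,T]\times\Omega$ we have
\begin{equation}\label{point}
\begin{aligned}
\frac{m^{2p}}{\vth}\le{}&C\delta^2(\cM d)^2+C_\delta K^{\frac{p-2}{4}}\cM_\gamma\big(d^2+|\ba|^2\big)\\
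&+C_\delta\big(\cM_0(|\bu|V)\big)^2+C_\delta m^{p-1}\cM_0(\nabla^2\pi_c)+C_{\delta,K}\frac{m^p}{t}.
\end{aligned}
\end{equation}
The parabolic maximal operator $\cM_0$ is bounded on $L^q((0,T)\times\Omega)$ for $q>1$. The operator $\cM_\gamma$ is bounded on $L^1$. Indeed, with $z$ extended by zero in time, $\cM_\gamma z\le C\sum_{j\ge0}2^{-j\gamma}\fint_{Q_{2^{-j}}}|z|$, and each average is a convolution with a probability density. All times in an admissible cylinder lie in $(t/2,t)$, so both bounds persist for the measure $t^N\dx\dt$.

We integrate \eqref{point} against this measure. For the pressure term we use H\"older's inequality with exponents $\frac{p+1}{p-1}$ and $\frac{p+1}{2}$. With \eqref{api} and $t^{N-1}\le1$, the result is
\[
\int_0^Tt^N\Phi\dt\le\big(C\delta^2+C_\delta K^{\frac{p-2}{4}}\big)\int_0^Tt^NW\dt+C_\delta\int_0^Tt^N\intom(|\bu|^2+m)V^2\dx\dt+C_{\delta,K}\int_0^TM\dt .
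\]
By \eqref{GN} and \eqref{energy}, $\|\bu\|_4^2\le CY^{1/2}$. Hence \eqref{GNV} gives, for every $\eps'>0$,
\[
\intom(|\bu|^2+m)V^2\dx\le CY^{1/2}\|V\|_4^2\le\eps'G+C_{\eps'}MY .
\]
It remains to choose first $\delta$, and then $K$ and $\eps'$.
\end{proof}

\subsection{Conclusion}
Let $\Psi(s):=\int_{\vth_*}^sh$, so that $0\le\Psi(s)\le Cs^{3/2}$. By \eqref{energy}, \eqref{th32} and Fubini's theorem, there is $t_0\in(0,\tau/2)$ with
\begin{equation}\label{t0}
\intom\Psi(\vth(t_0))\dx+\int_{t_0}^TM(t)\ln\frac1{t-t_0}\dt\le\frac C\tau .
\end{equation}
We move the origin of time to $t_0$, allow constants to depend on $\tau$, and set $X:=t^NZ$.

By \eqref{GNV}, $Y=Y^{1-p/2}Y^{p/2}\le CY^{1-p/2}M^{p/2}(M+G)^{1-p/2}$. Young's inequality and $N(p-1)=1$ give
\[
t^{N-1}Y\le\eps t^N(M+G)+C_\eps M(t^NY)^{\frac{2-p}{p}}\le\eps t^NG+C_\eps M(1+X).
\]
We multiply the inequality of Lemma~\ref{lemZ} by $t^N$ and integrate. Using the last estimate, $t^{N-1}I\le I$, and Lemma~\ref{key} on $(0,t)$ with small $\eps$, we find
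\begin{equation}\label{Xineq}
X(t)+c\int_0^ts^NW\ds\le C\int_0^t(M+I)(1+X)\ds .
\end{equation}
Gronwall's lemma and \eqref{energy} imply
\begin{equation}\label{logX}
\ln(1+X(t))\le C+C\int_0^tI\ds .
\end{equation}

To estimate the last integral, we test \eqref{i3} by $h$. Since $h\le C\ln(1+\vth)$, Jensen's inequality for the probability measure $m^p\dx/M$ gives
\[
\ddt\intom\Psi(\vth)\dx+I=\intom gh\dx\le CM\ln\Big(1+\intom m^p\vth\dx\Big)\le CM\ln(1+Z).
\]
Here we used $\intom m^p\vth\dx\le Y^{p/2}\|\vth\|_{2/(2-p)}\le CY\|\sqrt\vth\|_{1,2}^2\le CZ^2$. Now $\ln(1+Z)\le\ln(1+X)+N\ln(1/t)$, so \eqref{t0} yields
\[
\int_0^tI\ds\le C+C\int_0^tM\ln(1+X)\ds .
\]
We insert this into \eqref{logX} and apply Gronwall's lemma again. This bounds $X$, hence $\int I\ds$, and hence the left side of \eqref{Xineq}. In the original time variable we have proved
\begin{equation}\label{main}
\sup_{[\tau,T]}Z+\int_\tau^TW\dt\le C(\tau),
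\end{equation}
which contains Theorem~\ref{thmB}. \qed

\section{Proof of the global regularity - Theorem~\ref{thmA}}\label{sec3}

In the first four subsections we continue to work with a smooth solution as in Theorem~\ref{thmB}. We call a quantity \emph{controlled} in a space if, for every $\tau\in(0,T)$, its norm over the time interval $(\tau,T)$ is bounded by a constant depending only on $\tau,E,\bff,\cS^*,\kappa$. Inequalities are understood on such intervals. Constants and small exponents may depend on $\tau$.

\subsection{Time derivatives}
By \eqref{main}, $\bu$ is controlled in $L^\infty(L^q)$ for all $q<\infty$, and $g$ in $L^\infty(L^{2/p})$. Hence \eqref{upper} controls $\vth$ in $L^\infty(L^\infty)$. Put
\[
\bv:=\dert\bu,\qquad\zeta:=\dert\vth,\qquad\xi:=\dert w=\kappa(\vth)\zeta .
\]
We have $\|\Delta w\|_2^2+\|\nabla\vth\|_4^4\le CH$. Also, since $2p>2$,
\[
\|g\|_2^2+\|\bu\cdot\nabla\bu\|_2^2\le C\|V\|_4^4\le C(1+G).
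\]
Together with \eqref{api} and \eqref{main}, this controls $\bv$, $\dot\vth$ and $\zeta$ in $L^2(L^2)$.

Define
\[
j:=m^{\frac{p-2}{2}}|D\bv|,\qquad J:=\|j\|_2^2,\qquad\Lambda:=1+\|\zeta\|_{\frac4{2-p}}^2+\|\bv\|_4^2 .
\]
The inequalities of Sobolev, Korn and H\"older give $\|\bv\|_{4/(2-p)}\le C\|D\bv\|_{4/(4-p)}\le CJ^{1/2}$. By interpolation and \eqref{GN},
\begin{equation}\label{Lam}
\Lambda\le1+C\|\xi\|_2^{2-p}\|\xi\|_{1,2}^p+C\|\bv\|_2^{2-2/p}J^{1/p}.
\end{equation}
For any function $\overline m\ge1$ with $\|\overline m\|_2\le C$, H\"older's inequality and the bound for $\bu$ in $L^{4/(p-1)}$ give
\begin{equation}\label{Hol}
\big\|\overline m^{\frac p2}\zeta\big\|_2+\big\|\overline m^{\frac{2-p}{2}}(1+|\bu||\bv|)\big\|_2\le C\Lambda^{1/2}.
\end{equation}

The momentum equation can be written as
\begin{equation}\label{flux}
\bv=\PP\diver\cT,\qquad\cT:=\cS-\bu\otimes\bu+2D\Delta^{-1}\bff .
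\end{equation}
We have $|\dert\cT-\partial_\cD\cS^*D\bv|\le C(m^{p-1}|\zeta|+|\bu||\bv|+1)$. Thus \eqref{S1} and \eqref{Hol} imply
\begin{equation}\label{coer}
-\frac12\ddt\|\bv\|_2^2=(\dert\cT,D\bv)\ge cJ-C\Lambda .
\end{equation}
Next, we differentiate \eqref{i3} in time and test by $\xi$:
\[
\frac12\ddt\intom\kappa\zeta^2\dx+\|\nabla\xi\|_2^2=\intom\Big(\frac12\kappa'(\vth)\dot\vth\,\zeta^2+\vth\,\bv\cdot\nabla\xi+\xi\,\dert g\Big)\dx .
\]
Since $|\dert g|\le C(Vj+V^2|\zeta|)$, the right side is at most
\[
C\|\dot\vth\|_2\|\xi\|_2\|\xi\|_{1,2}+C\|\bv\|_2\|\nabla\xi\|_2+CJ^{1/2}\Lambda^{1/2}+C\Lambda .
\]
Let $e:=1+\|\bv\|_2^2+\intom\kappa\zeta^2\dx$. Combining these estimates with \eqref{Lam} and Young's inequality, we get
\[
\ddt e+c\big(J+\|\nabla\xi\|_2^2\big)\le C\big(1+\|\dot\vth\|_2^2\big)e .
\]
As $e$ is controlled in $L^1$, we can start Gronwall's lemma at a time in $(\tau/2,\tau)$ where $e\le C$. Using \eqref{Lam} once more, we conclude that
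\begin{equation}\label{ctrl}
e,\ J,\ \Lambda\ \text{ are controlled in }\ L^\infty,\ L^1,\ L^{\min\{p,2/p\}},\ \text{ respectively.}
\end{equation}

\subsection{A reverse H\"older inequality in time}

\begin{lemma}\label{lemv}
For every $\tau$ there is $r_0\in(2,3]$ such that $\sup_{[\tau,T]}\|\bv\|_{r_0}\le C$.
\end{lemma}

\begin{proof}
Let $\cJ:=J+\Lambda$. For $\tau/4\le t_1<t_2\le T$ set
\[
l:=t_2-t_1,\qquad\omega:=\int_{t_1}^{t_2}\cJ^{1/2}\dt,\qquad\overline\bv:=\fint_{t_1}^{t_2}\bv\dt=\frac{\bu(t_2)-\bu(t_1)}{l}.
\]
Take any $s_1,s_2,s_3\in[t_1,t_2]$ and let $\overline m(x):=\max_im(s_i,x)$. We claim that for all $i,k$
\begin{equation}\label{osc}
\big\|\overline m^{\frac{p-2}{2}}\big(D\bu(s_i)-D\bu(s_k)\big)\big\|_2+\big\|\overline m^{\frac{2-p}{2}}\big(\cT(s_i)-\cT(s_k)\big)\big\|_2\le C\omega .
\end{equation}
With $\mathcal V(\cD):=\langle\cD\rangle^{(p-2)/2}\cD$, we recall the standard inequalities (see \cite[Lemmas 2.1 and 2.2]{AF})
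\begin{align*}
|\cD_1-\cD_2|&\le C\big(\langle\cD_1\rangle+\langle\cD_2\rangle\big)^{\frac{2-p}{2}}|\mathcal V(\cD_1)-\mathcal V(\cD_2)|,\\
|\cS^*(\vth,\cD_1)-\cS^*(\vth,\cD_2)|&\le C\big(\langle\cD_1\rangle+\langle\cD_2\rangle\big)^{p-2}|\cD_1-\cD_2| .
\end{align*}
Fix $x$, and let $s_*$ be one of the three times at which $m(\cdot,x)=\overline m(x)$. Since $|\dert\mathcal V(D\bu)|\le Cj$, at $x$ we have
\begin{align*}
|D\bu(s_i)-D\bu(s_*)|&\le C\overline m^{\frac{2-p}{2}}\int_{t_1}^{t_2}j\dt,\\
|\cT(s_i)-\cT(s_*)|&\le C\int_{t_1}^{t_2}\Big(\overline m^{\frac{p-2}{2}}j+\overline m^{p-1}|\zeta|+|\bu||\bv|+1\Big)\dt .
\end{align*}
The triangle inequality, Minkowski's inequality and \eqref{Hol} prove \eqref{osc}.

By \eqref{flux}, \eqref{osc} and $\overline m^{p-2}\le m(s_i)^{p-2}$, for $s,t\in[t_1,t_2]$ we have
\[
\|\bv(t)-\bv(s)\|_2^2=-\big(\cT(t)-\cT(s),D\bv(t)-D\bv(s)\big)\le C\omega\big(J(t)^{1/2}+J(s)^{1/2}\big).
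\]
Averaging in $s$ and $t$ gives
\begin{equation}\label{Poin}
\fint_{t_1}^{t_2}\|\bv-\overline\bv\|_2^2\dt\le\frac{C\omega^2}{l}\le C\int_{t_1}^{t_2}\cJ\dt .
\end{equation}

Let $\chi(t):=\min\{1,4(t-t_1)/l\}$. We test the time derivative of \eqref{flux} by $\chi(\bv-\overline\bv)$ and integrate by parts in time. Dropping the nonnegative term at $t_2$, we obtain
\[
\int_{t_1}^{t_2}\chi\,(\dert\cT,D\bv)\dt\le\int_{t_1}^{t_2}\chi'\Big(\frac12\|\bv-\overline\bv\|_2^2+\big(\cT(t_2)-\cT(t),D\overline\bv\big)\Big)\dt\le\frac{C\omega^2}{l}.
\]
In the last step we used \eqref{Poin}, and \eqref{osc} with the times $t_1,t,t_2$. By \eqref{coer},
\begin{equation}\label{RH}
\fint_{t_1+l/4}^{t_2}\cJ\dt\le C\Big(\fint_{t_1}^{t_2}\cJ^{1/2}\dt\Big)^2+C\fint_{t_1}^{t_2}\Lambda\dt .
\end{equation}
The constant does not involve $\|D\bu\|_\infty$.

Extend $\cJ$ and $\Lambda$ by even reflection across $T$. For $s\le T$ we apply \eqref{RH} with $t_1=s-2\rho$ and $t_2=\min\{T,s+2\rho\}$, and for $s>T$ we use symmetry. This gives
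\[
\fint_{s-\rho}^{s+\rho}\cJ\dt\le C\Big(\fint_{s-2\rho}^{s+2\rho}\cJ^{1/2}\dt\Big)^2+C\fint_{s-2\rho}^{s+2\rho}\Lambda\dt
\]
whenever $(s-2\rho,s+2\rho)\subset(\tau/4,2T-\tau/4)$. By \eqref{ctrl}, $\cJ$ is bounded in $L^1$ and $\Lambda$ in a Lebesgue space with exponent above one. Gehring's lemma, in the form of \cite[Chapter V, Proposition 1.1]{Gi}, therefore bounds $\cJ$ in $L^q(\tau/2,T)$ for some $q>1$. So the right side of \eqref{Poin} is at most $Cl^{2\alpha}$, with some $\alpha>0$, provided $t_1\ge\tau/2$.

For $t\in[\tau,T]$ and $k\ge1$, let $\bv_k$ be the mean of $\bv$ over $(t-2^{-k}\tau,t)$. Then $\|\bv_{k+1}-\bv_k\|_2\le C2^{-\alpha k}$. Also $\|\bv_k\|_4\le C2^k$, because $\bv_k$ is a difference quotient of $\bu$. By interpolation, $\|\bv_1\|_{r_0}+\sum_k\|\bv_{k+1}-\bv_k\|_{r_0}\le C$ for $r_0>2$ close to $2$. Since $\bv_k\to\bv(t)$, the lemma follows.
\end{proof}

\subsection{H\"older continuity of the velocity gradient}
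We now argue at a fixed time $t\in[\tau,T]$. We have $\Delta w=\zeta+\bu\cdot\nabla\vth-g$ and $\|\nabla w\|_4^2\le C\|w\|_\infty\|\Delta w\|_2$. With \eqref{ctrl} and $V\ge1$, these give
\begin{equation}\label{Dw}
\|\nabla\vth\|_4^2+\|\Delta w\|_2\le C\|V\|_4^2 .
\end{equation}
Thus $A\le C\|V\|_4^4\le C(1+G)^{2-2/p}$, by \eqref{GN} with $q=4/p$. Moreover, $|\Delta\bu|=2|\diver D\bu|\le CV^{(2-p)/p}d$. Hence \eqref{ell}, Lemma~\ref{lemv} and the embedding $W^{1,2}\hookrightarrow L^q$ for $q<\infty$ yield
\[
cG\le(\bv-\bff,\Delta\bu)+CA\le C(1+G)^{1/p}+C(1+G)^{2-2/p}.
\]
Both exponents are less than one, so $G\le C$. By this bound and \eqref{Dw}, $\nabla\bu$ and $\nabla\vth$ are bounded in $L^q(\Omega)$ for all $q<\infty$.

Let $K:=\|m\|_\infty$. We use the perturbation argument of Meyers \cite{Me}, keeping track of $K$. On symmetric matrix fields, $\Pi:=2D\Delta^{-1}\PP\diver$ is the orthogonal projection onto symmetric gradients of solenoidal fields. It is bounded on $L^4$. By the Riesz--Thorin theorem, its norm on $L^{2+\delta}$ is at most $1+C\delta$ for $0\le\delta\le1$.

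Put $\cB:=\partial_kD\bu$ and $\mathcal A:=\partial_\cD\cS^*(\vth,D\bu)$. By \eqref{i1},
\[
\Pi(\mathcal A\cB)=2\partial_kD\Delta^{-1}\PP(\bv+\bu\cdot\nabla\bu-\bff)-\Pi(\partial_\vth\cS^*\,\partial_k\vth),
\]
and the right side is bounded in $L^{r_0}$. For $b:=\underline\nu/\overline\nu^2$, condition \eqref{S1} gives
\[
|\cB-b\mathcal A\cB|^2\le(1-b\underline\nu K^{p-2})|\cB|^2 .
\]
Since $\cB=\Pi(\cB-b\mathcal A\cB)+b\Pi(\mathcal A\cB)$, for $\delta\le r_0-2$ we obtain
\[
\|\cB\|_{2+\delta}\le(1+C\delta)(1-cK^{p-2})\|\cB\|_{2+\delta}+C .
\]
With a sufficiently small $c_1>0$, it follows that
\begin{equation}\label{Mey}
\|\nabla D\bu\|_{2+\delta}\le CK^{2-p}\qquad\text{for }\delta:=c_1K^{p-2}.
\end{equation}

We conclude by a logarithmic interpolation of Brezis--Gallou\"et type. We have
\[
V(x)\le\|V\|_1+C\int_{B_1(x)}\frac{|\nabla V(y)|}{|x-y|}\dy .
\]
Split the integral at a radius $\rho\in(0,1/2)$. Outside we use $\|\nabla V\|_2\le C$. Inside we use \eqref{Mey} and $|\nabla V|\le|\nabla D\bu|$. This gives
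\[
K^{p/2}\le C\Big(\ln\frac1\rho\Big)^{1/2}+CK^{2-p}\delta^{-1}\rho^{\frac{\delta}{2+\delta}}.
\]
For $\rho:=(2K)^{-6/\delta}$ the last term is bounded, and so $K^p\le CK^{2-p}\ln(2K)$. As $p>1$, we get $K\le C$. Now $\delta$ in \eqref{Mey} is bounded from below, and Morrey's embedding gives $\alpha>0$ with
\begin{equation}\label{Holder}
\sup_{[\tau,T]}\|U\|_{C^\alpha(\Omega)}\le C,\qquad U:=(\vth,\nabla\bu).
\end{equation}

\subsection{Higher derivatives}

\begin{lemma}\label{high}
Let $k\ge2$, $\alpha\in(0,1)$ and $C_0>0$. There are $b,c,C>0$ such that $e_k:=\|\nabla^{k+1}\bu\|_2^2+b\|\nabla^k\vth\|_2^2$ satisfies
\[
\ddt e_k+c\,e_k^{1+1/k}\le C
\]
at all times at which $\|U\|_{C^\alpha}\le C_0$ and $\vth\ge\vth_*$. This holds both for smooth solutions and for their Fourier--Galerkin approximations.
\end{lemma}

\begin{proof}
Let $n:=k+1$. For $0<i<n$ we have $\|\nabla^iz\|_{2n/i}\le C\|z\|_\infty^{1-i/n}\|\nabla^nz\|_2^{i/n}$. We apply this to the difference of $U$ and its mollification, which is small in $L^\infty$. For every $\eps>0$ we obtain
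\[
\|\nabla^iU\|_{2n/i}\le\eps\|\nabla^nU\|_2^{i/n}+C_\eps .
\]
Thus a product of at least two derivatives of $U$ of total order $n$ has $L^2$ norm at most $\eps\|\nabla^nU\|_2+C_\eps$. By the chain rule, the same bound holds for
\[
\nabla^n\cS-\partial_\cD\cS^*\,\nabla^nD\bu-\partial_\vth\cS^*\,\nabla^n\vth\qquad\text{and}\qquad\nabla^nw-\kappa\nabla^n\vth .
\]
It also holds for $\nabla^n(\bu\otimes\bu)$, $\nabla^k(\vth\bu)$ and $\nabla^kg$, since their $L^2$ norms are at most $C(1+\|\nabla^kU\|_2)$. Testing \eqref{i1} by $(-\Delta)^n\bu$ and \eqref{i3} by $(-\Delta)^k\vth$, we therefore get
\begin{align*}
\ddt\|\nabla^n\bu\|_2^2+c\|\nabla^{n+1}\bu\|_2^2&\le C\|\nabla^n\vth\|_2^2+\eps\|\nabla^nU\|_2^2+C_\eps,\\
\ddt\|\nabla^k\vth\|_2^2+c\|\nabla^n\vth\|_2^2&\le\eps\|\nabla^nU\|_2^2+C_\eps .
\end{align*}
Choose $b$ large and then $\eps$ small, and use $\|\nabla^kU\|_2\le C\|\nabla^nU\|_2^{k/n}$. Both test functions are admissible in the Galerkin scheme.
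\end{proof}

The differential inequality is superlinear, so it bounds $e_k$ on $[\tau,T]$ independently of $e_k(\tau/2)$. In view of \eqref{Holder}, every smooth solution as in Theorem~\ref{thmB} satisfies
\begin{equation}\label{Ck}
\|(\bu,\vth)\|_{C^k([\tau,T]\times\Omega)}\le C(k,\tau,E,\bff,\cS^*,\kappa)\qquad\text{for all }k .
\end{equation}
Time derivatives are recovered here from the equations.

\subsection{Smooth data}
Let $\bu_0,\vth_0$ be smooth with $\min\vth_0>\vth_*$, and consider the Fourier--Galerkin approximations. Fix $C_0>\|U(0)\|_{C^{1/2}}$. As long as $\|U\|_{C^{1/2}}\le C_0$ and $\vth\ge\vth_*$, Lemma~\ref{high} gives $e_k(t)\le e_k(0)+Ct$ for every $k$. The equations then bound $\dert U$ in $C^1(\Omega)$. Hence, for all sufficiently high orders of approximation, both conditions persist on a common time interval. By compactness we obtain a smooth solution on that interval. Since $g\ge0$, the minimum principle gives $\vth\ge\min\vth_0$.

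The difference $(\tilde\bu,\tilde\vth)$ of two smooth solutions satisfies, by \eqref{S1} and \eqref{kap},
\[
\ddt\big(\|\tilde\bu\|_2^2+\|\tilde\vth\|_2^2\big)+c\big(\|\nabla\tilde\bu\|_2^2+\|\nabla\tilde\vth\|_2^2\big)\le C\big(\|\tilde\bu\|_2+\|\tilde\vth\|_2\big)\big(\|\tilde\bu\|_{1,2}+\|\tilde\vth\|_{1,2}\big),
\]
with constants depending on the two solutions. Uniqueness follows from Gronwall's lemma.

Suppose that the maximal time of existence $T^*$ is finite. The total energy is bounded on $[0,T^*)$. We apply \eqref{Ck} with the origin of time at $\max\{0,T^*-1\}$ and let the final time increase to $T^*$. The solution extends smoothly to $T^*$ and can be restarted there, which is a contradiction. This proves Theorem~\ref{thmA} for smooth data, apart from {\bf B)}.

\subsection{Data of finite energy}
For data as in \eqref{data}, we mollify $\bu_0$ and $\vth_0$. This preserves the lower bound of $\vth_0$ and does not increase the energy. By \eqref{Ck}, a subsequence of the corresponding global solutions converges in $C^\infty_{loc}((0,\infty)\times\Omega)$. The limit, with the pressure given by $\Delta\pi=\diver\diver(\cS-\bu\otimes\bu)$, solves \eqref{i1}--\eqref{i3} and hence \eqref{i4}. It also inherits \eqref{energy} and the lower bound for $\vth$.

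It remains to prove continuity at $t=0$. For $t\le1$, smooth solenoidal $\boldsymbol\varphi$ and smooth $\varphi\ge0$, we claim that
\begin{gather*}
|(\bu(t)-\bu_0,\boldsymbol\varphi)|\le C_{\boldsymbol\varphi}t^{1/p},\qquad\|\bu(t)\|_2\le\|\bu_0\|_2+Ct,\\
\Big|\intom\Big(\frac{|\bu(t)|^2-|\bu_0|^2}{2}+\vth(t)-\vth_0\Big)\dx\Big|\le Ct,\qquad\big(\sqrt{\vth(t)}-\sqrt{\vth_0},\varphi\big)\ge-C_\varphi t .
\end{gather*}
It suffices to check this, with uniform constants, for the approximations. The first three bounds follow from \eqref{i1}, \eqref{gbound}, \eqref{energy} and the energy identities. For the last one, we test \eqref{i3} by $\varphi/\sqrt\vth$ and discard two nonnegative terms:
\[
\ddt\intom2\sqrt\vth\,\varphi\dx\ge\intom\Big(2\sqrt\vth\,\bu\cdot\nabla\varphi+\Delta\varphi\int_{\vth_*}^\vth\frac{\kappa(s)}{\sqrt s}\ds\Big)\dx\ge-C_\varphi .
\]

The first two bounds give $\bu(t)\to\bu_0$ in $L^2$ as $t\to0$. The third then gives $\|\vth(t)\|_1\to\|\vth_0\|_1$. The fourth gives, by density, $\liminf_{t\to0}(\sqrt{\vth(t)},\sqrt{\vth_0})\ge\|\vth_0\|_1$. Therefore $\sqrt{\vth(t)}\to\sqrt{\vth_0}$ in $L^2$, and so $\vth(t)\to\vth_0$ in $L^1$.

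\subsection{Long-time behaviour}
Let $\bff=0$. The total energy then equals $\vth_\infty$ at all times. Thus \eqref{Ck}, applied on $[t-1,t]$, bounds all derivatives of $(\bu,\vth)$ uniformly for $t\ge1$. In particular $g\ge c|D\bu|^2$ for $t\ge1$, and $\|\bu\|_2$ decays exponentially. By interpolation, so does $\|g\|_2$.

The mean value $\overline\vth=\vth_\infty-\frac12\|\bu\|_2^2$ of the temperature tends to $\vth_\infty$ exponentially. Testing \eqref{i3} by $\vth-\overline\vth$ gives
\[
\ddt\|\vth-\overline\vth\|_2^2+c\|\vth-\overline\vth\|_2^2\le C\|g\|_2^2 .
\]
So $\|\vth-\vth_\infty\|_2$ decays exponentially as well. Statement {\bf B)} now follows from $\|\nabla^kz\|_2^2\le\|z\|_2\|\nabla^{2k}z\|_2$ and the Sobolev embedding. The proof of Theorem~\ref{thmA} is complete. \qed

\end{document}
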